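\documentclass[10pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\def\p{\partial}
\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\ba{\mathbf a}
\def\bg{\mathbf g}
\def\bn{\mathbf n}
\def\bt{\mathbf t}
\def\cC{\mathcal C}
\def\hC{\widehat{\mathcal C}}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\sB{\mathsf B}
\def\sR{\mathsf R}
\def\Kb{K^{\bullet}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Finite time blow-up for the hypodissipative Navier--Stokes equations with a smooth force in the full range $0<\alpha<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the forced Navier--Stokes equations on $\R^3$ with dissipation $|\nabla|^\alpha$ develop singularities in finite time for every $\alpha\in(0,2)$. The force is smooth in space and time up to and including the blow-up time, with all derivatives in $L^2$. The solution starts from rest and has bounded energy, and its velocity becomes unbounded near every point of a line segment. C\'ordoba, Mart\'inez-Zoroa and Zheng had obtained blow-up for $\alpha<\frac{22-8\sqrt7}{9}\approx0.093$ with a force in $L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$. By partial regularity, a singular segment cannot occur at the endpoint $\alpha=2$.
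\end{abstract}

\section{Introduction}

This paper concerns the fractional Navier--Stokes system on $\R^3$,
\begin{equation}\label{fNS}
\p_tu+u\cdot\nabla u+\nabla P+\nu|\nabla|^\alpha u=f,\qquad \nabla\cdot u=0 .
\end{equation}
The unknowns are the velocity $u$ and the pressure $P$. The viscosity $\nu>0$ and the force $f$ are given, and $|\nabla|^\alpha$ has symbol $|\xi|^\alpha$. The classical system is the case $\alpha=2$, and $0<\alpha<2$ is the hypodissipative range. Smooth solutions with enough decay satisfy
\begin{equation}\label{energy}
\frac12\frac d{dt}\|u\|_{L^2}^2+\nu\||\nabla|^{\alpha/2}u\|_{L^2}^2=\int f\cdot u\,dx .
\end{equation}
This balance gives global regularity for $\alpha\ge\frac52$ \cite{L}. For smaller $\alpha$ it limits the size of the singular set. Suitable weak solutions are regular off a set of zero one-dimensional parabolic measure when $\alpha=2$ \cite{CKN}, and off a set of zero $(5-2\alpha)$-dimensional measure when $\frac32<\alpha<2$ \cite{TY}.

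C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} showed that classical solutions of \eqref{fNS} can break down when $\alpha<\frac{22-8\sqrt7}9$ and $f\in L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$. We extend this to the whole hypodissipative range and to smooth forces. Write $H^\infty=\bigcap_mH^m(\R^3)$.

\begin{thm}\label{thm}
Let $\alpha\in(0,2)$ and $\nu>0$. There are a force $f\in C^\infty([0,1];H^\infty)$ and a solution $u\in C^\infty([0,1);H^\infty)$ of \eqref{fNS}, with $u(\cdot,0)=0$, that have the following properties.
\begin{enumerate}
\item[(i)] $u\in L^\infty((0,1);L^2)\cap L^2((0,1);\dot H^{\alpha/2})$.
\item[(ii)] There are $c_0>0$, times $T_n\uparrow1$ and radii $r_n\downarrow0$ such that
\[
|u(x,T_n)|\ge c_0(1-T_n)^{-1/2}\qquad\text{whenever }x_1^2+x_2^2=r_n^2,\quad |x_3|\le\nu^{1/\alpha}.
\]
\item[(iii)] $\displaystyle\int_0^1\|\nabla u(\cdot,t)\|_{L^\infty}\,dt=\infty$.
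\end{enumerate}
\end{thm}

\begin{rem}
By (ii), the singular set contains a segment. The statement is therefore false for $\alpha=2$, by \cite{CKN}.
\end{rem}

\begin{rem}
Our force lies in the class used in \cite{CMZ}. The singularity is of a different kind, since the velocity in \cite{CMZ} stays bounded. We do not claim that $f$ has compact support in space, and we do not treat $f=0$ or $\alpha=0$.
\end{rem}

\subsection{Previous results on finite time singularities}
\begin{itemize}
\item \emph{The Euler equations.} Elgindi \cite{E} found singularities in the class $C^{1,\beta}$. C\'ordoba and Mart\'inez-Zoroa \cite{CM} built a cascade of vortex layers with a H\"older force. Alp\"oge and Buckmaster \cite{AB1} reached a smooth force. Unforced blow-up from smooth data was obtained by OpenAI \cite{OE} and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}.
\item \emph{The case $\alpha=2$.} OpenAI \cite{OA} constructed a point singularity with a smooth, compactly supported force, and Lei and Ren \cite{LR} simplified the proof. The background flow in these papers is asymptotically self-similar and is built for the Laplacian. As reported in \cite{LR}, Alp\"oge and Buckmaster have announced an unforced singularity for $\alpha=2$.
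\item \emph{The range $0<\alpha<2$.} The only published blow-up theorem that we know is that of \cite{CMZ}. Unreleased work of Alp\"oge and Buckmaster on the hypodissipative equations is mentioned in \cite{B,ABC}. We do not know which exponents it covers.
\end{itemize}

The closest work in method is \cite{OA}, from which we take three ideas. First, a swirling flow can be driven by the Reynolds stress of short waves that are seeded by a negligible force, amplified by the shear and then destroyed by viscosity. Second, two families of such waves produce any stress in the cone $\cH$ of \eqref{Hcone}. Third, fine radial oscillations of the shear can restore instability where it is missing.

Other tools also have precedents. The waves are of Kelvin type \cite{CC}. A fixed point formulation with frequency truncation is used in \cite{LR}. Raising the order of approximation from layer to layer is a device of \cite{CM2,ABC}, and our derivative bookkeeping follows \cite{I}. The new ingredients are the controllability result for columnar vortices in Section \ref{profiles}, and the use of algebraically growing waves, which produce stresses outside $\cH$. The proof does not depend on any of the blow-up theorems above.

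\subsection{Details about the proof}
Sections \ref{strategy}--\ref{parameters} are informal.

\subsubsection{Strategy of the proof}\label{strategy}
Every columnar vortex $U=V(r)e_\theta+W(r)e_z$ is a steady Euler flow. If waves exert on it a stress $T$, which is the radial flux of azimuthal and axial momentum, then it obeys the \emph{linear} equation
\[
\p_tU+\nu|\nabla|^\alpha U=-\cD_0T ,
\]
where $\cD_0$ is the radial divergence \eqref{D0}. We treat $T$ as a control, restricted to the stresses that amplified waves can produce. We show that this control can turn a vortex into a thinner and faster vortex of the same kind, and we repeat the operation infinitely often.

\subsubsection{Challenges in the proof}
Waves only remove energy from the mean flow, yet energy has to move towards the axis. We move it by fast, nearly reversible oscillations of the control. On an interval where the vortex is stable, these leave only the constraint that the total energy decreases.

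The classical instability of a swirling flow \cite{LS} needs the angular velocity $V/r$ to decrease outwards. It therefore cannot act at the maximum of $V/r$, which we must raise. However, a nearly rigid rotation with weak axial shear amplifies suitable waves like a large power of time (compare \cite{P}). These waves raise the maximum slightly, and we use them many times in succession.

Finally, the control cannot act on the axis, and the dissipation is nonlocal. We solve the linear equation for the mean flow on the whole space, and we let the dissipation fill in the thin core that the control misses.

\subsubsection{Vortex layers}
The solution is a smooth initial flow plus a sum of layers $v^{(n)}+w^{(n)}$, the $n$-th of which starts at time $T_n$. The field $v^{(n)}$ is a slender axisymmetric vortex. The field $w^{(n)}$ is a train of waves, present one at a time, which creates $v^{(n)}$ and has disappeared by time $T_{n+1}$.

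\subsubsection{Constrained choice of the parameters}\label{parameters}
At stage $n$ the vortex has radius $\delta=\lambda^{-n}$, length about one and speed $\delta^{-\gamma}$. The stage lasts for a time comparable to $\delta^\alpha$. There are four constraints.
\begin{itemize}
\item The waves need many turnover times $\delta^{1+\gamma}$, so $\gamma>\alpha-1$.
\item The axial displacement $\delta^{\alpha-\gamma}$ must be small, so $\gamma<\alpha$.
\item The energy per unit length $\delta^{2-2\gamma}$ must decrease, so $\gamma<1$.
\item The older layers must be slower than the new one, so $\gamma>0$.
\end{itemize}
They are compatible exactly when $0<\alpha<2$. Throughout the paper we take
\[
\gamma=\alpha/2,\qquad \nu=1 .
\]
Other viscosities are reached by the change $u\mapsto\nu^{1/\alpha}u(\nu^{-1/\alpha}x,t)$.

\subsubsection{Symmetry of the construction}
We write $x=(y,z)\in\R^2\times\R$ and use cylindrical coordinates $(r,\theta,z)$. A field is \textbf{axisymmetric} if its cylindrical components do not depend on $\theta$. A vector is \textbf{tangential} if it has no $e_r$ component, and we then identify it with the pair $(T_\theta,T_z)\in\R^2$. For a tangential axisymmetric field $T$ we set
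\begin{equation}\label{D0}
\cD_0T=r^{-2}\p_r(r^2T_\theta)\,e_\theta+r^{-1}\p_r(rT_z)\,e_z,\qquad \cD T=\cD_0T-\p_zT_z\,e_r .
\end{equation}
The field $\cD T$ is divergence free. We write $\Lambda=(-\Delta_y)^{\alpha/2}$, and $\PP$ is the Leray projector.

\subsection{Outline of the paper}
Section \ref{profiles} solves the control problem for columnar vortices. Section \ref{velocity} collects estimates for slender axisymmetric flows and for waves. In Section \ref{construction} we realize the control by waves, estimate the force and sum the layers.

\section{Profile estimates}\label{profiles}

A \emph{profile} is a bounded field $U=V(r)e_\theta+W(r)e_z$ on $\R^2$. Profiles are smooth unless we say otherwise. Put
\[
\Omega=V/r,\qquad \bg=-(r\Omega',W'),\qquad \ba=(a,b)=\bg/\Omega,\qquad D=\{\ba:|\ba|^2<2a\}.
\]
We call $\ba$ the \emph{shear}. The profile is \emph{stable} at $r$ if $\Omega>0$ and $\ba\in D$ there. This is equivalent to $|(V',W')|<V/r$, so stability is preserved by positive linear combinations. Integration by parts gives
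\begin{equation}\label{work}
\int U\cdot\cD_0T\;r\,dr=\int\bg\cdot T\;r\,dr,\qquad T\in C_c^\infty((0,\infty);\R^2).
\end{equation}

\subsection{The available stresses}
Fix an integer $M\ge10$. For $\ba,\kappa\in\R^2$ with $\kappa\cdot\ba\ne0$, define a matrix by
\begin{equation}\label{Bdef}
\sB(\ba,\kappa)\beta=\frac{(\kappa\cdot\beta)(2e_\theta-\ba)-2\beta_\theta\kappa}{\kappa\cdot\ba}.
\end{equation}
It will govern waves with tangential wave vector $\kappa$. It depends only on the line spanned by $\kappa$, so we may take $\kappa=(n_z,-n_\theta)$ for a unit vector $\bn$. Write $\ba=a_n\bn+a_\kappa\kappa$. In the basis $(\bn,\kappa)$,
\[
\sB=\begin{pmatrix}0&-(a_n-2n_\theta)/a_\kappa\\-2n_\theta/a_\kappa&-1\end{pmatrix}.
\]
Its eigenvalues are $p$ and $-1-p$, and $e$ is an eigenvector for $p$, where
\begin{equation}\label{pe}
p(p+1)=\frac{2n_\theta(a_n-2n_\theta)}{a_\kappa^2},\qquad e=(a_n-2n_\theta)\bn-pa_\kappa\kappa .
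\end{equation}
If there is a root $p>M$, we call $e=e(\ba,\kappa)$ an \emph{amplified direction}. It satisfies
\begin{equation}\label{eid}
\kappa\cdot e=-p\,\kappa\cdot\ba,\qquad \ba\cdot e=|e|^2>0 .
\end{equation}
Let $\cC(\ba)$ be the set of vectors $c_1e_1+c_2e_2$, where $c_1,c_2>0$ and $e_1,e_2$ are linearly independent amplified directions. Let also
\begin{equation}\label{Hcone}
\cH(\ba)=\{T:\ \ba\cdot T>0,\ (\ba\times T)^2<2a|T|^2\},\qquad \hC(\ba)=\cC(\ba)\cup\cH(\ba).
\end{equation}
Membership in each of these three cones is an open condition on $(\ba,T)$.

\begin{lem}\label{cones}
(i) If $\ba\notin\overline D$, then $\cH(\ba)\subset\cC(\ba)$. If $\ba\in\overline D$, then $\hC(\ba)=\cH(\ba)=\{T:\ba\cdot T>0\}$. In all cases $\hC(\ba)$ is convex.

(ii) If $a>0$, then $\ba\in\hC(\ba)$. If $0<a<2$ and $b>0$, then $(0,1)\in\hC(\ba)$.

(iii) There is $c_M\in(0,1)$ such that $(1,1)\in\hC(\ba)$ whenever $0<b\le c_M$ and $|a|\le c_Mb$.
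\end{lem}

\begin{proof}
(i) By \eqref{eid}, all amplified directions lie in the half-plane $\ba\cdot T>0$. So $\cC(\ba)$ is a possibly empty open sector of that half-plane. If $\ba\in\overline D$, the second inequality in \eqref{Hcone} follows from the first.

Let $\ba\notin\overline D$. We may assume $a>0$, since otherwise $\cH(\ba)$ is empty. Let $\bn\to\ba/|\ba|$ from either side. Then $a_\kappa\to0$ and $2n_\theta\to d:=2a/|\ba|\in(0,|\ba|)$. Hence $p\to\infty$ and
\[
e\to(|\ba|-d)\bn\pm\sqrt{d(|\ba|-d)}\,\kappa .
\]
The squared sine of the angle between these limits and $\ba$ is $2a/|\ba|^2$. So they span the two boundary rays of $\cH(\ba)$.

(ii) In both cases the vector lies in $\cH(\ba)$.

(iii) If $4a>b^2$, then $(a-b)^2<4a$, and so $(1,1)\in\cH(\ba)$. Suppose that $4a\le b^2$. For $q\in[0.1,0.8]$ take $n_\theta=qb/2$ and $n_z>0$. As $c_M\to0$ we have $a_n=b(1+o(1))$ and $a_\kappa=an_z-qb^2/2=o(b)$. If $a_\kappa\ne0$, then \eqref{pe} gives $p\to\infty$ and
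\[
e/b=\big(-\operatorname{sgn}(a_\kappa)\sqrt{q(1-q)},\ 1-q\big)+o(1).
\]
For $q=0.8$ we have $a_\kappa<0$, and the ratio of the first component to the second is $2+o(1)$. For some $q\in[0.1,0.2]$ we have $a_\kappa\ne0$, and the ratio is then at most $\frac12+o(1)$. So $(1,1)$ lies strictly between two amplified directions.
\end{proof}

\subsection{Controls}
Fix $R>0$. A \emph{control} for a profile $U_0$ is a smooth tangential field $\Phi(r,\sigma)$, $0\le\sigma\le1$, such that
\[
\Phi(\cdot,0)=0,\qquad \p_\sigma\Phi=\zeta(r)^2\,\bt(r,\sigma).
\]
Here $\zeta$ is smooth with support $[r_0,R]$ for some $r_0>0$, and $\bt$ is smooth on $[r_0,R]\times[0,1]$. We require that on this closed rectangle the profile $U_0-\cD_0\Phi(\cdot,\sigma)$ satisfies
\[
\Omega>0,\qquad \bt\in\cC(\ba).
\]
A control for $U_0$ is also a control for every profile close to $U_0$ in $C^1([r_0,R])$.

We build controls from simpler pieces. A profile is \emph{active} if $\Omega>0$ and $\hC(\ba)\ne\emptyset$ on $(0,R]$. A \emph{step} leads from an active profile $U$ to $U^+=U-\cD_0T$, where $T\in C_c^\infty((0,R);\R^2)$. It is of one of two types.
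\begin{itemize}
\item \emph{Type I.} $T=\tau(r)\bt_0$, with $\tau\ge0$ and $\bt_0$ constant. On $\supp\tau$, every profile on the segment from $U$ to $U^+$ has $\Omega>0$ and $\bt_0\in\hC(\ba)$.
\item \emph{Type II.} $U$ and $U^+$ are stable on a compact interval $J\subset(0,R)$ whose interior contains $\supp T$, and $\int U^+\cdot(U^+-U)\,r\,dr<0$.
\end{itemize}
In both cases every profile on the segment is active. In a step of type II they are all stable on $J$, and by \eqref{work} they all satisfy $\int\bg\cdot T\,r\,dr>0$.

\begin{lem}\label{chain}
Suppose that the shear of $U_0$ lies outside $\overline D$ on $(0,R]$, and that finitely many steps lead from $U_0$ to $U^{\rm end}$. Then $U_0$ has a control with $\|U_0-\cD_0\Phi(\cdot,1)-U^{\rm end}\|_{L^\infty}\le1$.
\end{lem}

\begin{proof}
Let $T_1,T_2,\dots$ be the stresses of the steps. Take disjoint compact intervals $J_1<J_2<\cdots$ in $(0,1)$. Let $\varsigma_i$ increase smoothly from $0$ to $1$, with $\varsigma_i'$ supported in the interior of $J_i$. We start from $\Phi=\sum\varsigma_i(\sigma)T_i$ and modify it three times. Each modification changes $\cD_0\Phi$ by as little as we wish in $L^\infty$. The last two are in the spirit of convex integration \cite{G}. The symbols $\Omega,\bg,\ba$ always refer to the current $U_0-\cD_0\Phi$.

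\emph{1. A background stress.} Take $r_0$ to the left of all the supports and all the intervals $J$. Take $\zeta$ positive on $(r_0,R)$. The cones $\hC(\ba)$ are convex and nonempty, and their graph is open. So a partition of unity gives a smooth $\bt_1\in\hC(\ba)$ on the rectangle. Add $\varepsilon\zeta^2\int_0^\sigma\bt_1$ to $\Phi$.

For small $\varepsilon>0$ all the open conditions persist. We then have $\p_\sigma\Phi=\zeta^2\bt$ with $\bt\in\hC(\ba)$, except perhaps inside the boxes $J\times J_i$ that belong to steps of type II.

\emph{2. Transport of energy.} In such a box the profile is stable, so we need only achieve $r\,\bg\cdot\p_\sigma\Phi>0$. Since $\int\bg\cdot T_i\,r\,dr>0$, we can write $\varsigma_i'\,r\,\bg\cdot T_i=E+\p_rF$, where $E\ge0$ and $F$ is smooth and supported in the interior of the box. Let $\chi$ be a cutoff supported in that interior and equal to one on $\supp F$. Put
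\[
\varphi_1(r,\sigma,\tau)=\chi\cos(\tau-\vartheta)\,\bg^\perp/|\bg|,\qquad\text{where }\ r\,\p_r\vartheta=2F .
\]
Adding a field $\varphi$ to $\Phi$ adds to $\bg$ the vector
\[
\mathcal G\varphi=\big(r(r^{-3}(r^2\varphi_\theta)')',\ (r^{-1}(r\varphi_z)')'\big).
\]
This operator satisfies $r(\psi\cdot\mathcal G\varphi-\varphi\cdot\mathcal G\psi)=(r(\psi\cdot\varphi'-\varphi\cdot\psi'))'$. Apply this to the coefficients of $\cos\tau$ and $\sin\tau$ in $\varphi_1$. Writing $\langle\cdot\rangle$ for the mean in $\tau$, we get
\[
\langle r\,\p_\tau\varphi_1\cdot\mathcal G\varphi_1\rangle=-\tfrac12\p_r(r\chi^2\p_r\vartheta)=-\p_rF .
\]
Let $\varphi_2$ be the periodic field parallel to $\bg$, of mean zero, that solves
\[
\bg\cdot\p_\tau\varphi_2=\langle\p_\tau\varphi_1\cdot\mathcal G\varphi_1\rangle-\p_\tau\varphi_1\cdot\mathcal G\varphi_1 .
\]
Add $N^{-1}\varphi_1+N^{-2}\varphi_2$, evaluated at $\tau=N^2\sigma$, to $\Phi$. The profile changes by $O(1/N)$ in $C^1_r$, so it stays stable in the box. Because $\bg\cdot\p_\tau\varphi_1=0$, the new value of $r\,\bg\cdot\p_\sigma\Phi$ is
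\[
\varepsilon r\zeta^2\,\bg\cdot\bt_1+E+O(1/N).
\]
This is positive on the box for large $N$. Now $\bt\in\hC(\ba)$ on the whole rectangle.

\emph{3. Leaving the disc.} Let $\mathcal E$ be the compact subset of the rectangle where $\ba\in\overline D$. It does not meet the sides $\sigma=0$, $r=r_0$ and $r=R$, on which the shear is that of $U_0$. Outside $\mathcal E$ we already have $\bt\in\cC(\ba)$. Fix a compact neighborhood of $\mathcal E$ that avoids these sides and on which $a>0$ and $\ba\cdot\bt>0$. There put $m_0=b/a$ and $v_0=a(1+m_0^2)$, so that $\mathcal E=\{v_0\le2\}$.

For $\varepsilon'\in(0,1)$, let $\chi$ be a cutoff that equals one on $\mathcal E$ and is supported in the part of this neighborhood where $v_0<2+\varepsilon'$. Put
\[
\mu=\chi\sqrt{(2+\varepsilon'-v_0)/a},\qquad v=v_0+a\mu^2 .
\]
Then $\mu$ is bounded independently of $\varepsilon'$, and $2<v\le2+\varepsilon'$ on $\supp\chi$.

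For any $\varepsilon''>0$ there is a smooth periodic function $\omega(r,\sigma,\tau)$ with $\langle\omega\rangle=0$, $\langle\omega^2\rangle=1$ and $t_z\omega\ge-\varepsilon''$. To see this, take two linearly independent functions $\omega_1,\omega_2$ of $\tau$ with mean zero, variance one and uniformly tiny negative parts; narrow spikes will do. Use $\omega_1$ where $t_z>0$ and $-\omega_2$ where $t_z<0$. Pass from one to the other by normalized convex combinations in the region where $|t_z|$ is tiny.

Put $m=m_0+\mu\omega$. We fix $\varepsilon''$, independently of $\varepsilon'$, so that $(1,m)\cdot\bt$ has a positive lower bound. Consider the loops
\[
\ba^\sharp=v\,\frac{(1,m)}{1+m^2}.
\]
They satisfy $|\ba^\sharp|^2=va^\sharp$, so they lie outside $\overline D$. Their angle with $\bt$ is less than $\pi/2$ by an amount independent of $\varepsilon'$. The condition $\bt\in\cH(\ba^\sharp)$ says that the squared sine of this angle is less than $2/v$. So for small $\varepsilon'$ we have $\bt\in\cH(\ba^\sharp)\subset\cC(\ba^\sharp)$ on $\supp\chi$.

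Reparametrize the loops by $d\tau'=(1+m^2)\,d\tau/(1+m_0^2+\mu^2)$. Their mean in $\tau'$ is then $a(1,m_0)=\ba$. Let $\varphi$ be the periodic solution of mean zero of $\p_{\tau'}^2\varphi=\Omega(\ba^\sharp-\ba)$. It vanishes where $\chi=0$. Add $N^{-2}\varphi(r,\sigma,Nr)$ to $\Phi$, with a new large $N$. The profile and $\bt$ change by $O(1/N)$, and the shear becomes $\ba^\sharp+O(1/N)$. The result is a control.
\end{proof}

\subsection{Concentrating a vortex}
We first choose the shape to be reproduced. Let
\[
U_1=\frac r{1+r^2}\,e_\theta+W_1e_z,\qquad W_1=-\varepsilon_0r^2\chi_0(r),
\]
where $\chi_0$ is a compactly supported cutoff equal to one on $[0,1]$. For this swirl, stability means $|W_1'|<2r/(1+r^2)^2$. We fix $\varepsilon_0>0$ so that this holds for all $r>0$.

Let $\chi_1$ be a cutoff equal to one on $[0,\frac14]$ and supported in $[0,\frac12)$. Let $\chi_2\ge0$ be a nonzero bump function in $(\frac12,1)$. For smooth $G\ge0$ supported in $[0,\frac14]$ put
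\[
d_G(r)=\chi_1(r)\int_0^rG-c_G\chi_2(r),\qquad\text{with $c_G$ chosen so that }\int d_G\,r\,dr=0 .
\]
Then $\int_0^rd_G\,r'dr'\ge0$ for all $r$. If $\int G$ is small, then $(W_1-d_G)'<0$ on $(0,1]$. Fix such a $G$ with $G(r)=3r$ near $0$, and set
\[
U_\infty=U_1-d_Ge_z .
\]
On the axis $U_\infty$ has $\Omega=1$, $\Omega''=-2$ and $W''<-3$. So it satisfies the open conditions
\begin{equation}\label{axis}
\Omega(0)>0,\qquad\Omega''(0)<0,\qquad W''(0)<-\sqrt{-2\Omega(0)\Omega''(0)} .
\end{equation}

The kernel of $e^{-s\Lambda}$ is a radial probability density with all derivatives in $L^1$. Choose $s_0>0$ small, and then $\varepsilon_*>0$ small, so that \eqref{axis} holds for every element of
\[
\cK=\{e^{-s_0\Lambda}U:\ U\text{ a measurable profile},\ \|U-U_\infty\|_{L^\infty}\le\varepsilon_*\}.
\]
This set is bounded in every $C^m(\R^2)$. By weak-$*$ compactness it is compact in $C^\infty_{\rm loc}$. By Taylor's formula we can now fix $R\le\frac14$ so that every $U_0\in\cK$ satisfies
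\begin{equation}\label{start}
\Omega>0,\qquad0<a<\tfrac12,\qquad b>0,\qquad b^2>2a\qquad\text{on }(0,R].
\end{equation}
None of these choices depends on $M$.

\begin{prop}\label{concentrate}
There are $C_0$ and $\lambda_0$, independent of $M$, with the following property. For every $\lambda\ge\lambda_0$, every $U_0\in\cK$ has a control with
\[
\|\cD_0\Phi(\cdot,1)+\lambda^\gamma U_\infty(\lambda\,\cdot)\|_{L^\infty}\le C_0 .
\]
\end{prop}

\begin{proof}
By Lemma \ref{chain}, it suffices to reach by steps a profile whose distance in $L^\infty$ from $\lambda^\gamma U_\infty(\lambda\,\cdot)$ is bounded in terms of $\cK$. We use a small radius $\rho_0$, which is chosen last. Constants in $O(\rho_0)$ may depend on $M$ and $\lambda$.

\emph{1. Flattening the axial velocity.} Let $\chi\in C_c^\infty((0,R))$ equal one on $[\rho_0,R/2]$ and be monotone on each side of this interval. Let $\overline W$ be the mean of $W_0$ for the measure $\chi\,r\,dr$. If the transitions of $\chi$ are narrow, then $W_0(R/2)<\overline W<W_0(\rho_0)$. The function
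\[
W=W_0+(1-\rho_0)\chi\,(\overline W-W_0)
\]
then has $W'<0$ on $(0,R]$. Moreover $\int_0^r(W_0-W)r'dr'$ is nonnegative and compactly supported. By Lemma \ref{cones}(ii), replacing $W_0$ by $W$ is a step of type I with $\bt_0=(0,1)$.

On $[\rho_0,R/2]$ the step multiplies $b$ by $\rho_0$. Since $b^2/a$ was bounded, the new profile is stable there. It is also within $O(\rho_0)$ of $U^{\rm res}=(V_0,\overline W)$ in $C^1$ there.

\emph{2. A reservoir of energy.} Suppose that $U$ is active, and stable on $[\rho,R/4]$ for some $\rho<R/8$. Suppose also that it is close to $U^{\rm res}$ in $C^1([R/4,R/2])$ and in $L^2(|y|<R/4)$. Let $\widetilde U$ be another profile on $r\le R/4$ that is stable on $[\rho,R/4]$ and equals $U$ near $[0,\rho]$. Define its \emph{cost} by
\[
d=\|\widetilde U-U\|_{L^2(|y|<R/4)}+\|\widetilde U-U\|_{C^1([R/8,R/4])} .
\]
Extend $\widetilde U-U$ to a field $Q$ supported in $r<R/2$. Adding multiples of two fixed bumps in $(R/4,R/2)$, we arrange
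\[
\int Q_\theta\,r^2dr=\int Q_z\,r\,dr=0,\qquad\|Q\|_{C^1([R/4,R/2])}\le Cd .
\]
Then $Q$ is $\cD_0$ of a field compactly supported in $(\rho,R/2)$. Fix a nonzero bump $\tau_0\ge0$ in $(R/4,R/2)$ and put
\[
U^+=U+Q-Ad\,\cD_0(\tau_0,0).
\]
On $[R/4,R/2]$ the shear of $U^{\rm res}$ lies in a compact subset of $D$ that depends only on $\cK$. So if $(1+A)d$ is small, then $U^+$ is stable there and \eqref{work} gives
\[
\int U^+\cdot(U^+-U)\,r\,dr\le Cd-C^{-1}Ad .
\]
For a large constant $A$ this is negative, and we have a step of type II. We call it the \emph{replacement} of $U$ by $\widetilde U$. It changes the profile by $O(d)$ in $C^1([R/4,R/2])$.

Consequently there is $\varepsilon_1>0$, depending only on $\cK$, such that after Part 1 we may perform any replacements of total cost at most $\varepsilon_1$. Between them we may take other steps supported in $r<R/8$, as long as these have total $L^2$ size $O(\rho_0)$. Fix $\varepsilon_2>0$ so that
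\[
U^\flat=((1-\varepsilon_2)V_0,\overline W)
\]
differs from $U^{\rm res}$ by at most $\varepsilon_1/4$ in the norm that defines the cost.

\emph{3. Joining profiles.} A profile can be continued to the right by prescribing its shear and integrating. It is stable wherever the prescribed shear lies in the convex set $D$.

Suppose that a profile is stable at a small radius $\rho$. Let $U^t$ be a profile that is stable on $(0,R/4]$, with $\Omega^t(0)<\Omega(\rho)$. Move the shear rapidly inside $D$ to $(1,0)$, and keep it there. Then $\Omega$ is proportional to $1/r$, and it crosses $\Omega^t$ transversally at a radius $r\le2\rho\,\Omega(\rho)/\Omega^t(0)$. Near the crossing, move the shear rapidly to that of $U^t$. By the intermediate value theorem we can place this second transition so that $\Omega=\Omega^t$ afterwards. Then $W-W^t$ is constant afterwards. Along the junction we have $|W'|<\Omega\le\Omega(\rho)$. We call this \emph{joining to $U^t$}.

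\emph{4. Raising the angular velocity.} Choose a smooth $\tau\ge0$ supported in $[2,3]$, such that $x^2\tau(x)$ is a positive multiple of $e^{-1/(3-x)}$ just to the left of $3$. Then $k=-x^{-3}(x^2\tau)'$ is positive and decreasing on some interval $[x_1,3)$. Multiply $\tau$ by a constant so that $\|\tau\|_{C^2}$ is small compared with $c_M$. Then take $b_0>0$ small in terms of $\tau$, $c_M$ and $\varepsilon_2$.

Suppose that the current profile is stable on $[\rho,R/4]$ and that $\omega:=\Omega(\rho)\ge\Omega_0(\rho_0)$. After Part 1 this holds with $\rho=\rho_0$. Just to the right of $\rho$, move the shear rapidly to $(b_0^2,b_0)\in D$, and keep it there up to $4\rho$. On $[2\rho,4\rho]$ we then have
\[
\Omega=\omega(1+O(b_0^2))>\Omega^\flat(0).
\]
Join to $U^\flat$ from $4\rho$, and perform the corresponding replacement.

Next apply the stress $T=b_0\omega\rho^2\tau(r/\rho)\,(1,1)$. With $x=r/\rho$, it adds $b_0\omega k(x)$ to $\Omega$, and it adds
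\[
b_0\omega\,\big(-xk',\ (x^{-1}(x\tau)')'\big)
\]
to $\bg$. On $[2\rho,3\rho]$, every profile on the segment therefore has
\[
0.9b_0\le b\le1.1b_0,\qquad|a|\le C(b_0+\|\tau\|_{C^2})b_0\le c_Mb .
\]
By Lemma \ref{cones}(iii) this is a step of type I.

On $[x_1\rho,3\rho]$ we have $k'\le0$, so the new shear has $0.9b_0^2\le a\le0.1$. Hence $2a-a^2\ge1.7b_0^2>b^2$. Thus the new profile is stable on $[x_1\rho,R/4]$, and
\[
\big(1+\tfrac12b_0k(x_1)\big)\omega\le\Omega(x_1\rho)\le2\omega .
\]
We repeat this pair of steps with $x_1\rho$ in place of $\rho$, until
\begin{equation}\label{raised}
\Omega(\rho)>\Omega^\flat(0)+\lambda^{1+\gamma}.
\end{equation}
The number of repetitions is bounded independently of $\rho_0$. So all the junctions end before a radius $\rho_1=O(\rho_0)$, and $\Omega$ is bounded independently of $\rho_0$. At each repetition the profile is $\overline We_z+O(\rho_0)$ on $[\rho_0,\rho_1]$. On $[\rho_1,R/4]$ it is $U^\flat$ plus a constant axial velocity of size $O(\rho_0)$. The total cost is at most $\varepsilon_1/4+O(\rho_0)$.

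\emph{5. The small vortex.} The profile $U^t=U^\flat+\lambda^\gamma U_1(\lambda\,\cdot)$ is a sum of two profiles that are stable on $(0,R/4]$. By \eqref{raised} we can join to it from $\rho$. The cost is at most
\[
C\lambda^{\gamma-1}\sqrt{\log\lambda}+O(\rho_0),
\]
where $C$ does not depend on $M$. Since $\gamma<1$, the first term is at most $\varepsilon_1/4$ for $\lambda\ge\lambda_0$. For small $\rho_0$, all the replacements are therefore allowed.

Finally, let $\widetilde G$ be $G$ multiplied by a cutoff, so that $\widetilde G(\lambda r)$ vanishes up to the end of the last junction and $\int|G-\widetilde G|=O(\rho_0)$. Subtract $\lambda^\gamma d_{\widetilde G}(\lambda r)$ from $W$. The corresponding stress is a nonnegative multiple of $(0,1)$. On its support we have $0<a<2$, and $W'<0$ both before and after. So this is a step of type I.

The resulting profile is $U^\flat+\lambda^\gamma U_\infty(\lambda\,\cdot)+O(\rho_0)$ on $[\rho_0,R/4]$. For $r\le\rho_0$ and for $r\ge R/4$, both it and $\lambda^\gamma U_\infty(\lambda\,\cdot)$ are bounded in terms of $\cK$.
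\end{proof}

\section{Velocity estimates}\label{velocity}

Fix $\lambda\ge\lambda_0$ so large that
\begin{equation}\label{lambda}
\lambda^{\gamma/2}\ge2,\qquad\lambda^{-\gamma}\Big(C_0+1+\sup_{U\in\cK}\|U\|_{L^\infty}\Big)\le\varepsilon_*/2 .
\end{equation}
Fix $s_0'>0$ such that $\|e^{-s\Lambda}U_\infty-U_\infty\|_{L^\infty}\le\varepsilon_*/2$ for $0\le s\le s_0'$. Put
\[
s_1=\lambda^{-\alpha}(s_0+s_0'),\qquad S=\frac{s_1}{1-\lambda^{-\alpha}},\qquad\delta=\delta_n=\lambda^{-n},\qquad T_n=1-S\delta_n^\alpha .
\]
The \emph{variables of stage $n$} are defined by
\[
u_{\rm physical}(\delta x,\,T_n+\delta^{1+\gamma}t)=\delta^{-\gamma}u(x,t).
\]
In these variables the projected left-hand side of \eqref{fNS} becomes
\[
\mathcal N(u)=\cL u+\PP(u\cdot\nabla u),\qquad\cL=\p_t+\epsilon|\nabla|^\alpha,\qquad\epsilon=\delta^{1-\gamma}.
\]
The physical times $T_{n+1}$ and $1$ correspond to $\epsilon t=s_1$ and $\epsilon t=S$. The physical height is $Z=\delta z$. We also put
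\[
c=\tfrac18\min\big(\gamma,\tfrac{1-\gamma}2\big),\qquad\mu=\delta^{4c},\qquad K=\delta^{-\eta},
\]
so that
\begin{equation}\label{gains}
\sqrt\epsilon\le\mu^2,\qquad\delta/\epsilon\le\mu^2 .
\end{equation}
The symbol $\Kb$ denotes a power of $K$ whose exponent depends only on $\alpha$. Finitely many such exponents occur. We fix $\eta=\eta(\alpha)>0$ so that $K^3$ and all these powers are at most $\delta^{-c/2}$. In particular, \emph{$\eta$ does not depend on $M$}. From now on $n$ is large in terms of $M$.

Let $\Gamma^m$ denote any product of $m$ of the vector fields
\[
\p_{y_1},\quad\p_{y_2},\quad y\cdot\nabla_y,\quad\p_Z=\delta^{-1}\p_z,\quad\p_t .
\]
Let $|u|_m$ be the largest supremum of $|\Gamma^ku|$, $k\le m$, over $\R^3\times[0,S/\epsilon]$. We write $F=\cO(A)$ if for every $m$
\begin{equation}\label{class}
|\Gamma^mF|\le n^{C_m}K^{(m-M+2)_+}A
\end{equation}
on the domain of $F$. Here $A$ may be a function. The constants $C_m$ may depend on $M$, but not on $n$ or on the background flow. We write $F=\cO_2(A)$ if the same bound holds for $\sup_t\|\Gamma^mF\|_{L^2(dy\,dZ)}$.

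The function $m\mapsto(m-M+2)_+$ is superadditive. This gives the following rules.
\begin{itemize}
\item $\cO(A)\,\cO(A')=\cO(AA')$ and $\cO(A)\,\cO_2(A')=\cO_2(AA')$.
\item A smooth function of $\cO(1)$ quantities is $\cO(1)$, provided that their values stay in a fixed compact subset of its domain.
\item A derivative $\Gamma$ costs a factor $K$, and $\p_z$ costs a factor $\delta K$.
\item $F=\cO_2(A)$ implies $F=\cO(K^2A)$, by Sobolev's inequality in $(y,Z)$.
\end{itemize}

\begin{lem}\label{mollify}
Let $u$ be axisymmetric and divergence free, with $|u|_M\le n^{3M}$. On $t\ge1$ there is an axisymmetric, divergence free field $u_K$ such that $\Gamma^ku_K=\cO(1)$ for $k\le2$, and $|u-u_K|_1\le Cn^{3M}K^{1-M}$.
\end{lem}

\begin{proof}
Let $\rho\in C_c^\infty(\R^4)$ be radial in $y$ and supported in $0<t<1$, with integral one and with vanishing moments of orders $1,\dots,M$. Let $u_1$ be the convolution of $u$ in $(y,Z,t)$ with $K^4\rho(K\,\cdot)$. The commutator of this operation with $y\cdot\nabla_y$ is the analogous convolution with $\dv_y(y\rho)$, whose moments of orders $0,\dots,M$ vanish. So the usual estimates give
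\[
|u-u_1|_1\lesssim K^{1-M}|u|_M,\qquad|\Gamma^mu_1|\lesssim K^{(m-M)_+}|u|_M ,
\]
the latter when $\Gamma^m$ contains at most $M$ factors $y\cdot\nabla_y$.

To remove this restriction, consider the group $(\mathsf S_\sigma u)(y)=(e^{-\sigma}u_y,u_z)(e^\sigma y)$, where $u_y$ is the horizontal part of $u$. It preserves axisymmetry and incompressibility, and its generator is $y\cdot\nabla_y$ plus a constant matrix. Put $u_K=\int\rho_1(\sigma)\mathsf S_{\sigma/K}u_1\,d\sigma$, where $\rho_1\in C_c^\infty(\R)$ satisfies the same moment conditions. Each additional factor $y\cdot\nabla_y$ can be moved onto $\rho_1$ at the cost of a factor $K$. Taylor's formula in $\sigma$ gives $|u_K-u_1|_1\lesssim K^{1-M}|u|_M$.
\end{proof}

For $F$ vanishing near $t=0$, let $\cL^{-1}F$ be the solution of $\cL v=F$ with zero initial value.

\begin{lem}\label{slender}
Let $A$ and $A'$ be constants.

(i) If $F=\cO_2(A)$, then $\PP F=\cO_2(A)$, $|\nabla|^\alpha F=\cO_2(K^2A)$ and $\cL^{-1}F=\cO_2(A/\epsilon)$.

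(ii) If $F=F_re_r$ is axisymmetric, and both $F$ and $y\cdot F$ are $\cO_2(A)$, then $\PP F=\cO_2(\delta KA)$.

(iii) Let $u$ and $v$ be axisymmetric and divergence free. If one of them is $\cO(A)$ and the other is $\cO_2(A')$, then $\PP(u\cdot\nabla v)=\cO_2(\delta K^2AA')$.
\end{lem}

\begin{proof}
(i) A Fourier multiplier $m(\xi)$ commutes with all our vector fields except $y\cdot\nabla_y$. Up to sign, its iterated commutators with that field have the symbols $(\xi_y\cdot\nabla_{\xi_y})^km$. These are bounded for $\PP$, and uniformly in $s$ for $e^{-s|\xi|^\alpha}$. For $|\xi|^\alpha$ they are $O(1+|\xi|^2)$. Now use Plancherel's theorem and Duhamel's formula.

(ii) Put $q(y)=-\int_1^\infty(y\cdot F)(\varsigma y)\,d\varsigma/\varsigma$, so that $\nabla_yq=F$. Minkowski's inequality gives $\|q\|_{L^2_y}\le\|y\cdot F\|_{L^2_y}$. The fields $y\cdot\nabla_y$, $\p_Z$ and $\p_t$ commute with this formula, and derivatives of $q$ that contain $\nabla_y$ are derivatives of $F$. Hence $q=\cO_2(A)$. Finally $\PP F=-\PP(\p_zq\,e_z)$.

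(iii) The swirl $u^\theta=u_\theta e_\theta$ is the odd part of $u$ under reflection in a plane through the axis. So it obeys the same bounds as $u$. Incompressibility gives
\begin{equation}\label{ur}
u_re_r=g_u\,y,\qquad g_u=-\int_0^1\p_zu_z(\varsigma y,z)\,\varsigma\,d\varsigma .
\end{equation}
This average is bounded on $L^\infty_y$ and on $L^2_y$. Thus $g_u$ gains a factor $\delta K$ over $u$ in either norm. Now
\[
u\cdot\nabla v=g_u\,y\cdot\nabla_yv+u_z\p_zv+g_vu^\theta+u^\theta\cdot\nabla v^\theta .
\]
The first three terms obey the claimed bound. The last one is $F=-u_\theta v_\theta e_r/r$. It has $y\cdot F=-u^\theta\cdot v^\theta$, so (ii) applies.
\end{proof}

Next we expand the dissipation of a wave. Let $\mathsf A=\{r_0/2\le r\le1\}$, and let $\Sigma$ be a compact axisymmetric subset of $\{r_0\le r\le R,\ |Z|\le2\}$.

\begin{lem}\label{dissipation}
Fix a time and a number $0<\hbar\le K^{-2}$. Let $\varphi$ be a real, possibly multivalued, phase on $\mathsf A$ for which $e^{i\varphi/\hbar}$ is single-valued. Suppose that $\nabla\varphi=\cO(1)$ on $\mathsf A$ and that $|\nabla\varphi|\simeq1$ on $\Sigma$. Let $w=\cO(1)$ be supported in $\Sigma$. Then for every $N$,
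\[
\Big\|\hbar^\alpha|\nabla|^\alpha(we^{i\varphi/\hbar})-e^{i\varphi/\hbar}\sum_{l<N}\hbar^lQ_lw\Big\|_{L^2(dx)}\le n^{C_N}\delta^{-1}(\hbar K)^N .
\]
Here $Q_0=|\nabla\varphi|^\alpha$. Each $Q_lw$ is a sum of terms
\[
q(\nabla\varphi)\,\nabla^{l_0}w\prod_{i\ge1}\nabla^{l_i}\nabla\varphi,\qquad\sum_{i\ge0}l_i=l,
\]
with $q$ smooth away from the origin. If $w$ and $\nabla\varphi$ are axisymmetric, then so is $Q_lw$.
\end{lem}

\begin{proof}
Write $|\xi|^\alpha=m_1+m_2$. Here $m_1\in C_c^\infty$ is radial, and $m_2$ vanishes on an annulus that contains a fixed neighborhood of $\nabla\varphi(\Sigma)$.

For $\xi\in\supp m_2$ we have $|\nabla\varphi-\xi|\gtrsim1+|\xi|$ on $\Sigma$, and $\Sigma$ has volume $O(1/\delta)$. After $N+4$ integrations by parts, the Fourier transform of $we^{i\varphi/\hbar}$ at $\xi/\hbar$ is at most
\[
n^C\delta^{-1}(\hbar K)^{N+4}(1+|\xi|)^{-N-4}.
\]
Since $(\hbar K)^3\le\hbar^{3/2}$, Plancherel's theorem shows that the contribution of $m_2$ belongs to the remainder.

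Let $k$ be the Schwartz kernel of $m_1$. The contribution of $m_1$ is $\int k(x')(we^{i\varphi/\hbar})(x-\hbar x')\,dx'$. By the decay of $k$, the region $|\hbar x'|>r_0/8$ belongs to the remainder. The rest is supported within distance $r_0/8$ of $\Sigma$, and it equals $e^{i\varphi(x)/\hbar}$ times
\[
\int_{|\hbar x'|\le r_0/8}k(x')\,w(x-\hbar x')\exp\Big(-ix'\cdot\int_0^1\nabla\varphi(x-\varsigma\hbar x')\,d\varsigma\Big)dx' .
\]
Expand the integrand in $\hbar$ by Taylor's formula. Its $N$-th derivative is at most $n^CK^N|k(x')|(1+|x'|)^{2N}$. In the Taylor coefficients, extend the integral back to $\R^3$. Integrating a monomial against $k(x')e^{-ix'\cdot\nabla\varphi(x)}$ gives a derivative of $m_1$ at $\nabla\varphi(x)$, which on $\Sigma$ is a derivative of $|\xi|^\alpha$. This gives the stated form. The whole computation commutes with rotations.
\end{proof}

The last estimate describes the growth and decay of an amplitude. Let $\sB_*$ and $d_*$ be real, time-independent and $\cO(1)$ on $\Sigma$. Assume that $d_*\simeq1$, and that the matrix $\sB_*$ is bounded, with eigenvalues $p_*>M$ and $-1-p_*$. Let $\tau$ be a translate of $t$. For $K\le\tau\le n^2K^2$ define
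\begin{equation}\label{weight}
\mathsf P=(\tau/K^2)^{p_*}\exp\Big(-\frac{d_*}{1+\alpha}(\tau/K^2)^{1+\alpha}\Big).
\end{equation}
Then $\mathsf P\lesssim1$ and $\int\mathsf P^2d\tau/\tau\simeq1$. Within distance one of either endpoint we have $\mathsf P\lesssim K^{-M}$.

\begin{lem}\label{ode}
Let $\sB$ and $d\ge0$ be $\cO(1)$, with $|\sB-\sB_*|+|d-d_*(\tau/K^2)^{1+\alpha}|\le K^{-1}$ on $\Sigma$. Let $j$ be a fixed nonzero integer, and let
\[
\tau\p_\tau\beta=(\sB-|j|^\alpha d)\beta+G .
\]
(i) If $G$ and $\beta|_{\tau=K}$ are $\cO(A\mathsf P)$ for a constant $A$, then $\beta=\cO(A\mathsf P)$.

(ii) If $j=1$, $G=0$ and $\beta=\mathsf Pe_*$ at $\tau=K$, where $\sB_*e_*=p_*e_*$, then $|\beta/\mathsf P-e_*|\lesssim nK^{-1}|e_*|$.
\end{lem}

\begin{proof}
In the time variable $\log\tau$ the interval has length $O(n)$. The homogeneous equation for $\beta/\mathsf P$ has the matrix
\[
\sB_*-p_*-(|j|^\alpha-1)d+O(K^{-1}).
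\]
The matrix $\sB_*-p_*$ generates a uniformly bounded semigroup, and the scalar term is nonpositive. Gronwall's inequality gives (ii). It also bounds the propagator of $\beta$ from $\tau'$ to $\tau\ge\tau'$ by $C\mathsf P(\tau)/\mathsf P(\tau')$. So (i) holds without derivatives.

A spatial derivative of $\beta$ solves the same equation. Its additional sources are products of derivatives of the coefficients with lower derivatives of $\beta$. Induction and superadditivity give \eqref{class}, with a loss of a power of $n$ at each order. Time derivatives are then read off from the equation.
\end{proof}

\section{The construction}\label{construction}

\subsection{The induction}
Let $u$ be a smooth, axisymmetric and divergence free flow on the physical interval $[T_n,1]$. We consider two hypotheses, stated in the variables of stage $n$.
\begin{itemize}
\item[(H1)] $|u|_M\le n^{3M}$.
\item[(H2)] There is $U_0\in\cK$ such that $\|u-e^{-\epsilon t\Lambda}U_0\|_{C^1_y(|y|\le1)}\le\delta^c$ for all $|Z|\le1+\frac1n$ and $0\le t\le S/\epsilon$.
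\end{itemize}
For a force in physical variables put $\|f\|_{(m)}=\sup_t\sum_{k\le m}\|\nabla_{t,x}^kf\|_{L^2(\R^3)}$.

\begin{prop}\label{layer}
There is $C_1=C_1(\alpha)$, and for every $M\ge10$ there is $n(M)$, with the following property. Let $n\ge n(M)$, and let $u$ satisfy (H1) and (H2). Then there are divergence free fields $v,w\in C^\infty([T_n,1];H^\infty)$, vanishing near $T_n$, such that:
\begin{enumerate}
\item[(a)] $w$ is supported in a compact subinterval of $(T_n,T_{n+1})$;
\item[(b)] $v$ is axisymmetric, $|v|_m<\infty$ for all $m$, and $|v|_{M+1}\le n^{3M}$;
\item[(c)] $u+v$ satisfies (H2) at stage $n+1$;
\item[(d)] the physical force $f_n$ that corresponds to $\mathcal N(u+v+w)-\mathcal N(u)$ satisfies
\[
\|f_n\|_{(m)}\le\delta_n^{\,\eta M/2-C_1(m+1)}\qquad\text{for }2m<M .
\]
\end{enumerate}
\end{prop}

The proof takes up Sections \ref{leading}--\ref{force}.

\subsection{The leading part of the layer}\label{leading}
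Since $\cK$ is compact, finitely many of the controls from Proposition \ref{concentrate} serve all $U_0\in\cK$. Constants that depend on the control therefore depend only on $M$. Let $\Phi$ be one of these controls that serves $U_0$.

By the definition of $\cC$ and compactness, there is a finite smooth partition $\sum_l\chi_l(r,\sigma)^2=1$ on the rectangle with the following property. To each $l$ belong two fields $\kappa=(m/r,k)$, with constants $m\in\{0,1\}$ and $k\in\R$. On $\supp\chi_l$ they give linearly independent amplified directions, of which $\bt$ is a positive combination. This remains true, with uniform margins, for profiles that are close in $C^1$. We choose the finite cover of $\cK$ fine enough that these partitions and margins serve all of its members.

Let $\chi^{(n)}(Z)\in[0,1]$ equal one for $|Z|\le1+\frac1{n+1}$ and vanish for $|Z|\ge1+\frac1n$, with $m$-th derivative $O(n^{2m})$. Let $\varsigma\in C_c^\infty((0,s_c))$ satisfy $\int\varsigma^2=1$. The number $s_c\le\lambda^{-\alpha}s_0'$ is fixed below in terms of $M$. Put
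\[
\sigma=\chi^{(n)}(Z)^2\int_0^{\epsilon t}\varsigma^2,\qquad\Phi_n(r,Z,t)=\Phi(r,\sigma).
\]
Then
\begin{equation}\label{target}
\p_t\Phi_n=\epsilon\sum_l\varrho_l^2\,\bt(r,\sigma),\qquad\varrho_l=\chi^{(n)}(Z)\,\varsigma(\epsilon t)\,\zeta(r)\,\chi_l(r,\sigma).
\end{equation}
The leading part of $v$, and a columnar model for $u+v$, are
\[
v_0=-\cL^{-1}\cD\p_t\Phi_n,\qquad\overline U=e^{-\epsilon t\Lambda}U_0-\int_0^te^{-\epsilon(t-t')\Lambda}\cD_0\p_t\Phi_n\,dt' .
\]
The proof of Lemma \ref{slender}(i) and Sobolev's inequality give
\begin{equation}\label{v0}
\sup_t\|\Gamma^mv_0\|_{L^2(dy\,dZ)}\lesssim n^{2m+2},\qquad|v_0|_m\lesssim n^{2m+6}.
\end{equation}
The operator $\cD-\cD_0$ contains $\p_z=\delta\p_Z$. Also $|e^{-s|\xi|^\alpha}-e^{-s|\xi_y|^\alpha}|\le s|\xi_z|^\alpha$. The same argument therefore gives
\begin{equation}\label{v0U}
\|v_0-(\overline U-e^{-\epsilon t\Lambda}U_0)\|_{C^1_y}\le n^C\delta^{\min(1,\alpha)}\le\delta^{3c}.
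\end{equation}

Integration by parts in time gives
\[
\overline U=e^{-\epsilon t\Lambda}U_0-\cD_0\Phi_n+\epsilon\int_0^te^{-\epsilon(t-t')\Lambda}\Lambda\cD_0\Phi_n\,dt' .
\]
Hence
\begin{equation}\label{short}
\|\overline U-(U_0-\cD_0\Phi_n)\|_{C^1_y}\le C(M)s_c\qquad\text{for }\epsilon t\le s_c .
\end{equation}
We fix $s_c$ so that the right-hand side is less than one and lies within the margins above.

For $|Z|\le1+\frac1{n+1}$ the model $\overline U$ does not depend on $Z$. By \eqref{short}, \eqref{lambda} and Proposition \ref{concentrate}, at $\epsilon t=s_c$ it has the form $\lambda^\gamma U^\sharp(\lambda y)$, with $\|U^\sharp-U_\infty\|_{L^\infty}\le\varepsilon_*/2$. Afterwards it evolves freely. So for these $Z$, and for $\epsilon t\ge s_1$,
\begin{equation}\label{reproduce}
\overline U=\lambda^\gamma\big(e^{-\lambda^\alpha(\epsilon t-s_1)\Lambda}U_0^+\big)(\lambda y),\qquad U_0^+=e^{-s_0\Lambda}e^{-(s_0'-\lambda^\alpha s_c)\Lambda}U^\sharp\in\cK .
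\end{equation}

\subsection{The waves}\label{waves}

\subsubsection{The schedule and the unknowns}
Divide time into \emph{rounds} $[t_*,t_*+K^3]$, with $t_*\in K^3\mathbb N$. In each round we place two waves, one for each of the two fields $\kappa$, for every $l$ such that $\Sigma=\supp\varrho_l(\cdot,t_*)$ is nonempty. The waves get disjoint time slots of length $n^2K^2$ inside the round. So at most one wave is present at any time, and we usually omit its index. Let $\tau\in[0,n^2K^2]$ be the time since the start of its slot. Each $\varrho_l$ and $\bt$ attached to a wave is evaluated at $t_*$.

Let $\Omega_*$ and $\ba_*$ belong to $\overline U(\cdot,t_*)$. On $\Sigma$ let $\sB_*=\sB(\ba_*,\kappa)$, with the exponent $p_*>M$ and the direction $e_*$ from \eqref{pe}. Let $1/h$ be the integer part of $(\epsilon K^{2+2\alpha})^{-1/\alpha}$, so that $h\le\mu^2\Kb$. Put
\[
d_*=\epsilon h^{-\alpha}K^{2+2\alpha}\,|\Omega_*\,\kappa\cdot\ba_*|^\alpha\simeq1 .
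\]
These quantities define the weight $\mathsf P$ of the wave by \eqref{weight}.

The unknown $X$ has three parts:
\begin{itemize}
\item a real, axisymmetric, divergence free field $v'$ that vanishes for $t\le2$;
\item for each wave, a real function $\psi'(r,Z,\tau)$ on $\mathsf A\times[0,n^2K^2]$;
\item for each wave, finitely many tangential fields $\beta_j'(r,Z,\tau)$, $j\in\mathbb Z\setminus\{0\}$. They are defined for $K\le\tau\le n^2K^2$, are supported in $\Sigma$, and satisfy $\beta_{-j}'=\overline{\beta_j'}$.
\end{itemize}
Primes no longer denote derivatives. We say that $X$ has \emph{size} $A$ if
\[
v'=\cO_2(A),\qquad\psi'=\cO(A),\qquad\beta_j'=\cO(A\mathsf P),
\]
uniformly over the waves, and the range of $j$ is bounded independently of $n$.

Let $X$ have size $\delta^c$. Put
\[
v=v_0+v',\qquad\bar u=u_K+v .
\]
From now on $\Omega,\bg,\ba$ belong to the tangential part of $\bar u$. We have $\Gamma^k\bar u=\cO(1)$ for $k\le2$. The model $\overline U$ changes by $O(\epsilon K^3)$ in $C^1_y$ during a round. With (H2), Lemma \ref{mollify} and \eqref{v0U}, this gives
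\begin{equation}\label{close}
|\bar u-\overline U(\cdot,t_*)|+|\nabla_y(\bar u-\overline U(\cdot,t_*))|\le K^{-2}\qquad\text{on $\Sigma$, throughout the round.}
\end{equation}

\subsubsection{The phase}
Put
\[
\phi=m\theta+kz+\psi,\qquad\psi=-\int_0^\tau(m\Omega+k\bar u_z)\,d\tau+\psi' .
\]
Since $m/h$ is an integer, $e^{i\phi/h}$ is single-valued. We have
\begin{equation}\label{eikonal}
\p_t\phi+\bar u\cdot\nabla\phi=\p_t\psi'+\bar u_r\p_r\psi+\bar u_z\p_z\psi .
\end{equation}
The gradient $\xi=\nabla\phi$ is axisymmetric. Its radial and tangential parts are
\[
\xi_r=\int_0^\tau\kappa\cdot\bg\,d\tau+\p_r\psi',\qquad\xi_{\rm tan}=\kappa+\p_z\psi\,e_z .
\]
Let $\tau\ge K$, and put $\ell=\xi_{\rm tan}/\xi_r$ on $\Sigma$. The field $\xi/\tau$ is $\cO(1)$ on $\mathsf A$. By \eqref{close}, on $\Sigma$ we have
\begin{equation}\label{xi}
\xi_r/\tau=\Omega_*\,\kappa\cdot\ba_*+O(K^{-2}),\qquad\tau\ell=\frac{\kappa}{\Omega_*\,\kappa\cdot\ba_*}+O(K^{-2}).
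\end{equation}
In particular $\tau/\xi_r$, $\tau\ell$ and $\tau^2\p_t\ell$ are $\cO(1)$ there.

\subsubsection{The amplitude equations}
Given tangential amplitudes $\beta_j$, put
\[
w_j^\circ=\beta_j-(\ell\cdot\beta_j)e_r,\qquad w_j=w_j^\circ+\frac h{ij}\curl\frac{w_j^\circ\times\xi}{|\xi|^2},\qquad\widetilde w=\sum_{j\ne0}w_je^{ij\phi/h}.
\]
Since $\xi\cdot w_j^\circ=0$, the $j$-th term of $\widetilde w$ is the curl of $\frac h{ij}|\xi|^{-2}(w_j^\circ\times\xi)e^{ij\phi/h}$. So it is divergence free, which means that $\frac{ij}h\,\xi\cdot w_j=-\dv w_j$. This identity removes the factor $1/h$ from the self-interaction:
\begin{equation}\label{self}
\widetilde w\cdot\nabla\widetilde w=\sum_jI_je^{ij\phi/h},\qquad I_j=\sum_{j_1+j_2=j}\Big(w_{j_1}\cdot\nabla w_{j_2}-\frac{j_2}{j_1}(\dv w_{j_1})w_{j_2}\Big).
\end{equation}
In particular $I_0=\dv\sum_jw_j\otimes w_{-j}$.

For an axisymmetric field $F$ we have
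\[
\bar u\cdot\nabla F+F\cdot\nabla\bar u=\mathcal AF+\mathcal A_1F,\qquad\mathcal AF=2\Omega\,e_z\times F-F_r\,\bg .
\]
Every term of $\mathcal A_1$ contains $\bar u_r$ or $\p_z$. By \eqref{ur}, it gains a factor $\delta\Kb$ on $\Sigma$.

Fix an integer $N\ge\eta M/c$. Apply Lemma \ref{dissipation} with $\hbar=h/\tau$ and $\varphi=j\phi/\tau$. Then the expression
\[
\cL\widetilde w+\bar u\cdot\nabla\widetilde w+\widetilde w\cdot\nabla\bar u+\widetilde w\cdot\nabla\widetilde w-I_0
\]
equals $\sum_{j\ne0}F_je^{ij\phi/h}$, up to the remainder in that lemma and terms that contain the factor \eqref{eikonal}. Here
\begin{align*}
F_j&=L_jw_j^\circ+E_j,\qquad L_j=\p_t+\mathcal A+\epsilon h^{-\alpha}|j\xi|^\alpha,\\
E_j&=L_j(w_j-w_j^\circ)+\mathcal A_1w_j+I_j+\epsilon\hbar^{-\alpha}\sum_{1\le l<N}\hbar^lQ_lw_j .
\end{align*}

To eliminate the pressure, define
\[
\Pi F=F_{\rm tan}-F_r\ell,\qquad\mathcal T_jF=-\frac h{ij}\nabla(F_r/\xi_r).
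\]
Then
\[
Fe^{ij\phi/h}=(\Pi F+\mathcal T_jF)e^{ij\phi/h}+\nabla\Big(\frac{hF_r}{ij\xi_r}e^{ij\phi/h}\Big).
\]
We use this identity $N$ times. Modulo gradients, $F_j$ may be replaced by
\begin{equation}\label{projected}
\Pi L_jw_j^\circ+\Pi\widetilde E_j+\mathcal T_j^NF_j,\qquad\text{where }\ \widetilde E_j=E_j+\sum_{1\le l<N}\mathcal T_j^lF_j .
\end{equation}
Direct computation gives
\begin{equation}\label{principal}
\Pi L_jw_j^\circ=\tau^{-1}(I+\ell\otimes\ell)\big(\tau\p_\tau-\sB+|j|^\alpha d\big)\beta_j ,
\end{equation}
where $d=\tau\epsilon h^{-\alpha}|\xi|^\alpha$ and
\[
\sB\beta=\tau(I+\ell\otimes\ell)^{-1}\big[\Omega(\ell\cdot\beta)(2e_\theta-\ba)-2\Omega\beta_\theta\,\ell-(\p_t\ell\cdot\beta)\,\ell\big].
\]
Both $\sB$ and $d$ are $\cO(1)$. By \eqref{close}, \eqref{xi} and \eqref{Bdef}, they differ from $\sB_*$ and $d_*(\tau/K^2)^{1+\alpha}$ by at most $n^CK^{-2}$. So Lemma \ref{ode} applies.

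\subsubsection{Matching the stress}
Let $\beta^{\rm hom}$ be the real solution in Lemma \ref{ode}(ii). It is $\cO(\mathsf P)$ by part (i), because derivatives of $K^{-p_*}$ produce only powers of $\log K=O(n)$. Let $\vartheta(\tau)$ be a cutoff with bounded derivatives. We take it supported in $(K,n^2K^2)$ and equal to one on $[K+1,n^2K^2-1]$. Define
\[
H=-2\int\vartheta^2(\ell\cdot\beta^{\rm hom})\,\beta^{\rm hom}\,d\tau .
\]
Then $H=\cO(1)$. By \eqref{xi}, \eqref{eid} and Lemma \ref{ode}(ii),
\[
H=\Big(\frac{2p_*}{\Omega_*}\int\vartheta^2\mathsf P^2\frac{d\tau}\tau\Big)\big(e_*+O(n/K)\big),
\]
and the scalar factor is comparable to one.

Let $H_1,H_2$ be these vectors for the two waves with the same round and the same $l$. By the choice of the fields $\kappa$, we can solve $\bt=c_1H_1+c_2H_2$ on $\Sigma$ with $c_1,c_2\simeq1$. For the $i$-th of the two waves we put
\[
\beta^{\rm pr}=\sqrt{\epsilon K^3c_i}\;\varrho_l\,\beta^{\rm hom},\qquad\beta_j=\mathbf 1_{|j|=1}\,\beta^{\rm pr}+\mu\sqrt\epsilon\,\beta_j' .
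\]
These fields are smooth and supported in $\Sigma$. Summing over all waves, we define
\[
w=\sum\vartheta\widetilde w,\qquad\sR=\sum\vartheta^2\sum_jw_j\otimes w_{-j},\qquad T^{\rm pr}=-2\sum\vartheta^2(\ell\cdot\beta^{\rm pr})\,\beta^{\rm pr}.
\]
By \eqref{target}, for every round and \emph{for every $X$},
\begin{equation}\label{exact}
\int_{t_*}^{t_*+K^3}T^{\rm pr}\,dt=K^3\,\p_t\Phi_n(\cdot,t_*).
\end{equation}

\subsection{Estimating the layer}\label{fixedpoint}
Put
\[
Y=\int_0^tT^{\rm pr}\,dt-\Phi_n,\qquad E_0=u_K\cdot\nabla v+v\cdot\nabla u_K+v\cdot\nabla v+\dv\sR-\cD T^{\rm pr}.
\]
The nonoscillatory part of $\mathcal N(u_K+v+w)-\mathcal N(u_K)$ is
\begin{equation}\label{mean}
\cL v'+\cD\p_tY+\PP E_0 .
\end{equation}
We define $\mathcal F(X)=(\hat v,\hat\psi,\hat\beta_j)$ by the following linear problems. All their coefficients and right-hand sides are computed from $X$.
\begin{equation}\label{map}
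\begin{aligned}
\cL\hat v&=-\cD\p_tY-\PP E_0,&\hat v|_{t=0}&=0,\\
\p_\tau\hat\psi&=-\bar u_r\p_r\psi-\bar u_z\p_z\psi,&\hat\psi|_{\tau=0}&=0,\\
\big(\tau\p_\tau-\sB+|j|^\alpha d\big)\hat\beta_j&=-\frac{\tau}{\mu\sqrt\epsilon}(I+\ell\otimes\ell)^{-1}\Pi\widetilde E_j,\qquad&\hat\beta_j|_{\tau=K}&=0.
\end{aligned}
\end{equation}
The map $\mathcal F$ preserves the symmetry, reality and support conditions on $X$. It at most doubles the range of $j$. At a fixed point, \eqref{mean}, \eqref{eikonal} and the sum of the first two terms of \eqref{projected} would vanish.

\begin{lem}\label{contraction}
Suppose that $X$ and $\widetilde X$ have size $\delta^c$, and that $X-\widetilde X$ has size $A$. Then $\mathcal F(X)$ has size $\delta^{3c}$, and $\mathcal F(X)-\mathcal F(\widetilde X)$ has size $\delta^{3c}A$.
\end{lem}

\begin{proof}
For a quantity $G$ that depends on $X$, write $G\prec B$ if
\[
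G(X)=\cO(B\Kb)\qquad\text{and}\qquad G(X)-G(\widetilde X)=\cO(AB\Kb).
\]
Define $\prec_2$ in the same way, with $\cO_2$ in place of $\cO$. These relations respect products, derivatives and time integrals over one round. They also respect the smooth compositions used above. Indeed, the arguments of those compositions are $\cO(1)$ and lie near values that do not depend on $X$, so the mean value formula applies.

\emph{The coefficients.} We have $v\prec_2 1$. Hence
\[
\bar u,\ \psi,\ \xi/\tau,\ \tau/\xi_r,\ \tau\ell,\ \sB,\ d\ \prec\ 1 .
\]
The difference of two solutions $\beta^{\rm hom}$ has zero initial value. It solves the equation of Lemma \ref{ode} with a source that is $\cO(A\Kb\mathsf P)$. So $\beta^{\rm hom}\prec\mathsf P$, and then $H\prec1$ and $\sqrt{c_i}\prec1$. It follows that
\begin{equation}\label{amps}
w_j\prec\sqrt\epsilon\,\mathsf P,\qquad w_j-w_j^\circ\prec h\sqrt\epsilon\,\mathsf P,\qquad\beta_j-\mathbf 1_{|j|=1}\beta^{\rm pr}\prec\mu\sqrt\epsilon\,\mathsf P .
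\end{equation}

\emph{The phase.} By \eqref{ur} we have $\bar u_r\prec\delta$ on $\mathsf A$. Also $\p_z\psi\prec\delta$. So $\hat\psi\prec\delta$.

\emph{The amplitudes.} Relative to $\sqrt\epsilon\,\mathsf P$, the four terms of $E_j$ gain the factors $h$, $\delta$, $\sqrt\epsilon$ and $h$. For the third term we used $\mathsf P^2\lesssim\mathsf P$, and for the fourth we used $\epsilon\hbar^{-\alpha}\le1$. The terms $\mathcal T_j^lF_j$ with $l\ge1$ also gain $h$. In both sums over $l$, the $l$-th term carries the factor $h^l$ and $l$ derivatives. Since $hK\le1$, the exponent in $\Kb$ does not depend on $N$. By \eqref{gains},
\[
\widetilde E_j\prec\mu^2\sqrt\epsilon\,\mathsf P .
\]
Apply Lemma \ref{ode} to $\hat\beta_j$, and then to the equation for the difference of two such solutions. This gives $\hat\beta_j\prec\mu\mathsf P$.

\emph{The mean flow.} By Lemma \ref{slender}(iii), the projection of the first three terms of $E_0$ is $\prec_2\delta$.

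The tensor $\sR$ is symmetric and axisymmetric, and $\sR\prec\epsilon$. It is supported in $r_0\le r\le R$, $|Z|\le2$, where $\cO$ bounds imply $\cO_2$ bounds. With $T=(\sR_{r\theta},\sR_{rz})$ we have
\[
\dv\sR=\cD T+\Big(\p_r\sR_{rr}+\frac{\sR_{rr}-\sR_{\theta\theta}}r\Big)e_r+\p_z\big(2\sR_{rz}e_r+\sR_{\theta z}e_\theta+\sR_{zz}e_z\big).
\]
By Lemma \ref{slender}(ii), $\PP(\dv\sR-\cD T)\prec_2\delta\epsilon$. By \eqref{amps}, $T-T^{\rm pr}\prec\mu\epsilon$. Therefore
\[
\cL^{-1}\PP E_0\prec_2\delta/\epsilon+\mu\lesssim\mu .
\]

It remains to treat $Y$. By \eqref{exact}, its value at the end of a round does not depend on $X$. That value is the error in a Riemann sum of step $K^3$ for the integral of $\p_t\Phi_n$. Since $\p_t^2\Phi_n=\cO(\epsilon^2)$, and the time interval has length $O(1/\epsilon)$, this error is $\cO(\epsilon K^3)$. Inside a round we have $\p_tY\prec\epsilon$. Hence $Y\prec_2\epsilon$, and
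\[
\cL^{-1}\cD\p_tY=\cD Y-\epsilon\cL^{-1}|\nabla|^\alpha\cD Y\prec_2\epsilon .
\]
So $\hat v\prec_2\mu$. The lemma follows, because $\mu\Kb\le\delta^{3c}$.
\end{proof}

We do not need the iteration to converge. We take
\[
X=\mathcal F^N(0),
\]
and we let $v$ and $w$ be the corresponding fields. Since $N$ depends only on $M$ and $\alpha$, so do all the constants. By Lemma \ref{contraction}, $X$ has size $\delta^{3c}$ and $X-\mathcal F(X)$ has size $\delta^{3cN}$.

We can now prove parts (a)--(c) of Proposition \ref{layer}. For large $n$, the rounds that contain waves lie in a compact subset of $0<\epsilon t<s_c$. This gives (a). Next,
\[
|v'|_{M+1}\le n^CK^5\delta^{3c}\le\delta^{2c}.
\]
Together with \eqref{v0} and $2M+8<3M$, this gives (b).

By (H2) and \eqref{v0U}, we have $\|u+v-\overline U\|_{C^1_y(|y|\le1)}\le2\delta^c$ for $|Z|\le1+\frac1{n+1}$. Passing to the variables of stage $n+1$ multiplies this bound by at most $\lambda^{-\gamma}\le\frac12\lambda^{-c}$. By \eqref{reproduce}, it also turns $\overline U$ into the free evolution of $U_0^+$. This gives (c).

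\subsection{Estimating the force}\label{force}
We first bound $\mathcal N(u+v+w)-\mathcal N(u)$ in $L^\infty_tL^2_x$, in the variables of stage $n$. In this subsection $C$ depends only on $\alpha$. Factors $n^{C_m}$ are absorbed into $\delta^{-1}$ by increasing $n(M)$. Modulo gradients, the difference consists of the following terms.
\begin{enumerate}
\item \emph{The defects of the iteration.} These come from \eqref{mean}, from \eqref{eikonal} multiplied by $ijw_j/h$, and from the first two terms of \eqref{projected}. By \eqref{principal} and \eqref{map}, each is obtained by applying the operator on the left of \eqref{map} to $X-\mathcal F(X)$. They are at most $\delta^{3cN-C}$.
\item \emph{The remainders of the two expansions.} These are the terms $\mathcal T_j^NF_j$ and the remainder in Lemma \ref{dissipation}. They are at most $\delta^{-C}(hK)^N\le\delta^{cN-C}$.
\item \emph{Switching the waves on and off.} These are the terms $(\p_\tau\vartheta)\widetilde w$ and $(\vartheta^2-\vartheta)(\widetilde w\cdot\nabla\widetilde w-I_0)$. They are supported where $\mathsf P\lesssim K^{-M}$, so they are at most $\delta^{\eta M-C}$.
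\item \emph{The mollification.} This is $(u-u_K)\cdot\nabla(v+w)+(v+w)\cdot\nabla(u-u_K)$. By Lemma \ref{mollify} it is at most $\delta^{\eta M-C}$.
\end{enumerate}
Returning to physical variables costs a fixed power of $\delta$. Since $cN\ge\eta M$, we obtain
\[
\|f_n\|_{(0)}\le\delta^{\eta M-C}.
\]

For the derivatives a crude bound is enough. We have
\[
\mathcal N(u+v+w)-\mathcal N(u)=\cL(v+w)+\PP\big(u\cdot\nabla(v+w)+(v+w)\cdot\nabla(u+v+w)\big).
\]
Each derivative of $v$ or $w$ costs at most $\delta^{-C}$, and (H1) controls $M$ derivatives of $u$. So
\[
\|f_n\|_{(2m)}\le\delta^{-C(m+1)}\qquad\text{for }2m<M .
\]
Extend $f_n$ by zero to $[0,1]$. Interpolation between the orders $0$ and $2m$ gives (d). This completes the proof of Proposition \ref{layer}. \qed

\subsection{Proof of Theorem \ref{thm}}
\emph{The initial flow.} Let $n_0\ge n(10)$ be large. In the variables of stage $n_0$, let $U=e^{-(s_0+\epsilon t)\Lambda}U_\infty$. Write it as
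\[
U=\cD_0\Psi,\qquad\Psi=\Big(r^{-2}\int_0^rV\rho^2d\rho,\ r^{-1}\int_0^rW\rho\,d\rho\Big).
\]
Put $u^{(n_0)}=\cD(\chi\Psi)$. Here $\chi(r,Z,\epsilon t)$ is a fixed cutoff that is compactly supported in $(r,Z)$ and independent of $r$ for $r\le1$. It equals one for $r\le1$, $|Z|\le2$, $t\ge0$, and it vanishes for $\epsilon t\le-s_0/2$.

This field is smooth, axisymmetric, divergence free and compactly supported in space. For large $n_0$ it vanishes near the physical time $0$. It satisfies (H2) with no error, and it satisfies (H1) with $M=10$. Its physical force $f^{\rm in}$ belongs to $C^\infty([0,1];H^\infty)$.

\emph{Adding the layers.} Suppose that $u^{(n)}$ satisfies (H1) and (H2) at stage $n$, with $M=M_n$ and $n\ge n(M_n)$. Proposition \ref{layer} gives $v^{(n)}$, $w^{(n)}$ and $f_n$, which we extend by zero to earlier times. Put $u^{(n+1)}=u^{(n)}+v^{(n)}$.

Passing from stage $n$ to stage $n+1$ multiplies each norm $|\cdot|_m$ by at most $\lambda^{-\gamma}\le\frac12$. So, measuring each flow at its own stage,
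\begin{equation}\label{recursion}
|u^{(n+1)}|_m\le\tfrac12\big(|u^{(n)}|_m+n^{3M}\big),\qquad m\le M+1 .
\end{equation}
Thus (H1) and (H2) hold at stage $n+1$ with the same $M$. We put $M_{n+1}=M+1$ if $n+1\ge n(M+1)$ and (H1) also holds with $M+1$. Otherwise we put $M_{n+1}=M$.

We claim that $M_n\to\infty$. If not, then $M_n=M$ for all large $n$. The norms $|u^{(n)}|_{M+1}$ are finite by (b), so \eqref{recursion} gives $|u^{(n)}|_{M+1}\le C+n^{3M}$. This is eventually less than $n^{3(M+1)}$, and then $M_n$ would have been raised. This contradiction proves the claim.

\emph{The solution.} In physical variables put
\[
u=u^{(n_0)}+\sum_{n\ge n_0}\big(v^{(n)}+w^{(n)}\big),\qquad f=f^{\rm in}+\sum_{n\ge n_0}f_n .
\]
The first sum is finite on compact subintervals of $[0,1)$. So $u\in C^\infty([0,1);H^\infty)$ and $u(\cdot,0)=0$. By (a), the waves $w^{(n)}$ do not overlap in time with any later layer. The forces therefore telescope, and
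\[
\p_tu+\PP(u\cdot\nabla u)+|\nabla|^\alpha u=f\qquad\text{on }[0,1).
\]
This is \eqref{fNS} with $P=(-\Delta)^{-1}\dv\dv(u\otimes u)$.

Fix $m$. Since $M_n\to\infty$, part (d) gives $\|f_n\|_{(m)}\le\lambda^{-n}$ for all large $n$. Hence $f\in C^\infty([0,1];H^\infty)$. Statement (i) now follows from \eqref{energy}.

At time $T_n$ we have $u=u^{(n)}$. By \eqref{start} and compactness, $V_0(R)$ has a positive lower bound on $\cK$. So for large $n$, (H2) gives $|u(x,T_n)|\gtrsim\delta_n^{-\gamma}$ when $r=R\delta_n$ and $|x_3|\le1$. Since $\delta_n^{-\gamma}=S^{1/2}(1-T_n)^{-1/2}$, this is (ii).

Finally, the standard energy estimate gives
\[
\frac d{dt}\|u\|_{H^3}\le C\|\nabla u\|_{L^\infty}\|u\|_{H^3}+\|f\|_{H^3}.
\]
If the integral in (iii) were finite, then $u$ would stay bounded in $H^3$, and hence in $L^\infty$. This contradicts (ii). \qed

\end{document}
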